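\documentclass[oneside]{amsart}
\usepackage[mathscr]{eucal}
\usepackage{amssymb, amsmath, array, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{THM}{Theorem}
\newtheorem{Q}{Question}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Oo}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ev}{\mathrm{ev}}

\begin{document}

\title[Foliations with Trivial Canonical Class]
{Holomorphic Foliations with Trivial Canonical Class on Rationally Connected Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a singular holomorphic foliation of arbitrary codimension with trivial canonical class on a rationally connected projective manifold is either uniruled or induced by an abelian Lie algebra of vector fields. On $\PP^n$ the non-uniruled ones keep a trivial tangent sheaf under deformation, whatever their singular set. We also prove that a foliation of degree $d$ on $\PP^n$, again of arbitrary codimension, either has a non-zero transverse symmetry or is the pull-back of a foliation of dimension at most $d/2$.
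\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and Statement of Results}

This paper is about singular holomorphic foliations whose degree is small compared with their dimension. Our aim is to describe them without any restriction on the codimension. The main ambient space is $\PP^n$, but the first theorem holds on every rationally connected projective manifold, and so on every Fano manifold.

We write $\mathscr F_q(n,d)$ for the space of foliations of codimension $q$ and degree $d$ on $\PP^n$, and $p=n-q$ for their dimension. The canonical class of such a foliation is $K_\F=\Oo_{\PP^n}(d-p)$, so it is trivial exactly when $d=p$. The remaining terms are defined in \S\ref{S:defs}, after a review of earlier work.

\subsection{Known Results}

Foliations of degree zero and one on $\PP^n$ were classified in \cite{CeDe} and \cite{LPT13}. Degree two was settled by Cerveau and Lins Neto \cite{CL} for $q=1$, and recently by Corr\^ea and Muniz \cite{CM} for every $q$. For degree three and $q=1$ see \cite{CLP}. Cukierman and Pereira \cite{CP} constructed many irreducible components of $\mathscr F_q(n,d)$, for arbitrary $q$, from Lie algebras of vector fields.

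The structure results that hold in all degrees are governed by $K_\F$.
\begin{enumerate}
\item[(a)] If $K_\F$ is not pseudo-effective, for instance if $d<p$, then $\F$ is uniruled \cite{BM,CaPa}.
\item[(b)] If $q=1$, $K_\F\equiv0$ and $\F$ is not uniruled, then a finite \'etale cover of the ambient manifold is a product $Y\times Z$ with $K_Y$ trivial, and $\F$ lifts to the pull-back of a foliation on $Z$ with trivial tangent sheaf. This is the theorem of Loray, Pereira and Touzet \cite{LPT18}. See \cite{Touzet} for regular foliations and \cite{Druel,DO} for singular ambient spaces.
\item[(c)] If $q=1$ and free rational curves can be moved along $\F$ in a non-algebraic way, then $\F$ is transversely homogeneous \cite{LPT20}.
\end{enumerate}

For $q\ge2$ much less is available. A foliation with $K_\F\equiv0$ on a non-uniruled manifold is regular \cite{LPT18}, and regular foliations with $K_\F\equiv 0$ are studied in \cite{PT,DPPT}. H\"oring and Peternell \cite{HP} prove algebraicity of the leaves when $c_2(T\F)\neq0$ and all reflexive symmetric powers of $T\F$ are stable. As far as we know, no general analogue of (b) or (c) was known for singular foliations of higher codimension, even on $\PP^n$.

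\subsection{Motivation: Recognizing Group Actions}

A $p$-dimensional subalgebra of $\mathfrak{sl}(n+1,\C)$ that acts locally freely outside a set of codimension two induces a foliation with trivial tangent sheaf, hence with $d=p$. These are the foliations studied in \cite{CeDe} and in Section 6 of \cite{CP}. One would like to know how much of $\mathscr F_q(n,n-q)$ they account for.

\begin{Q}\label{Q:1}
When is a foliation with trivial canonical class induced by a group action?
\end{Q}

By Theorems 1 and 2 of \cite{CP}, a trivial tangent sheaf stays trivial under deformation if the singular set, or its non-Kupka part when $q=1$, has codimension at least three.

\begin{Q}\label{Q:2}
Can this hypothesis be replaced by a condition on the general leaf?
\end{Q}

\subsection{Basic Definitions}\label{S:defs}

A {\bf foliation} $\F$ on a complex projective manifold $X$ is given by a saturated subsheaf $T\F\subset TX$ closed under the Lie bracket. Its rank is the dimension $p$ of $\F$, and its corank is the codimension $q$. We denote by $X^\circ$ the open set where $T\F$ is a subbundle. Its complement, the singular set, has codimension at least two. The normal bundle on $X^\circ$ is $N\F=TX/T\F$, and the {\bf canonical class} is $K_\F=(\det T\F)^*$.

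Near a point of $X^\circ$ the foliation is defined by a submersion $u=(u_1,\dots,u_q)$ with connected fibers, called {\bf plaques}. The letter $u$ will always denote such a submersion. On $\PP^n$ a foliation of degree $d$ is the kernel of a twisted form $\omega\in \mathrm H^0(\PP^n,\Omega^q(d+q+1))$, and $\mathscr F_q(n,d)$ is the quasi-projective variety of the classes $[\omega]$.

An irreducible subvariety is {\bf tangent} to $\F$ if it meets $X^\circ$ and its tangent space at a general point lies in $T\F$. The foliation is {\bf uniruled} if a general point of $X$ lies on a rational curve tangent to $\F$. It is {\bf purely transcendental} if a very general point lies on no algebraic curve tangent to $\F$.

A {\bf transverse symmetry} of $\F$ is a section of $N\F$ on $X^\circ$ that is locally of the form $\sum\eta_i(u)\,\partial/\partial u_i$. Transverse symmetries form a Lie algebra. When $q=1$, a non-zero one is dual to a closed rational $1$-form defining $\F$.

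\subsection{Main Results}

The first theorem answers Question \ref{Q:1} for all foliations without rational curves in their general leaves.

\begin{THM}\label{T:main}
Let $X$ be a rationally connected projective manifold and $\F$ a foliation on $X$, of any codimension, such that $-K_\F$ is pseudo-effective, for instance trivial. Then either $\F$ is uniruled, or
\[
T\F=\mathfrak a\otimes\Oo_X
\]
for an abelian Lie subalgebra $\mathfrak a\subset \mathrm H^0(X,TX)$. In the second case $\F$ is purely transcendental.
\end{THM}

Nothing is assumed about the singularities of $\F$, and $T\F$ is not assumed to be locally free. A uniruled foliation is the pull-back of a foliation on a variety of smaller dimension, see \S\ref{S:algpart}. So every foliation of $\PP^n$ with $d\le p$ comes either from a smaller variety or from commuting matrices.

Like the proofs of (b) and (c), our proof slides rational curves along the leaves. Those proofs rely on features of codimension one. What replaces them here is that a rational curve through a point $x$ is determined, up to finitely many choices, by a finite jet of its projection to the local space of leaves. Hence the operation of sliding curves from $x$ to a point $y$ of the same leaf is \emph{algebraic}, although the leaf is not. From it we extract algebraic transformations of $X$ that move points along their leaves, and these give the vector fields.

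The second theorem answers Question \ref{Q:2}.

\begin{THM}\label{T:stable}
Let $\F\in\mathscr F_q(n,n-q)$ be a foliation that is not uniruled. Then $\F$ has a Zariski-open neighborhood in $\mathscr F_q(n,n-q)$ in which every foliation has trivial tangent sheaf and is induced by an abelian subalgebra of $\mathfrak{sl}(n+1,\C)$.

Consequently, an irreducible component of $\mathscr F_q(n,n-q)$ either consists entirely of uniruled foliations, or is birational to an irreducible component of the variety of abelian subalgebras of dimension $n-q$ in $\mathfrak{sl}(n+1,\C)$.
\end{THM}

It is proved in \S\ref{S:applications}, together with a second consequence of Theorem \ref{T:main}, which concerns Poisson structures of arbitrary rank on Fano manifolds.

The third theorem goes beyond the range $d\le p$. It has content whenever $d<2p$, and in particular for all foliations of degree three and dimension at least two.

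\begin{THM}\label{T:sym}
Let $\F$ be a foliation of dimension $p$ and degree $d$ on $\PP^n$, of any codimension. There is a dominant rational map $\pi:\PP^n\dashrightarrow B$, possibly constant, with the following properties.
\begin{enumerate}
\item On a general fiber $F$ of $\pi$, the foliation $T\F\cap TF$ has dimension at least $p-d/2$. It is the common kernel of a finite, possibly empty, set of closed rational $1$-forms on $F$.
\item If the Lie algebra of transverse symmetries of $\F$ has trivial center, then $\F$ is the pull-back under $\pi$ of a foliation of dimension at most $d/2$.
\end{enumerate}
\end{THM}

For $q=1$, Theorems \ref{T:main} and \ref{T:sym} are essentially contained in \cite{LPT18} and \cite{LPT20}. Table \ref{table} collects what is now known on $\PP^n$ for arbitrary $q$.

\begin{table}[ht]
\centering
\begin{tabular}{|c|p{2.9in}|c|}
\hline
{\bf Degree} & {\bf Structure} & {\bf Reference}\\
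\hline\hline
$d<p$ & uniruled & \cite{BM}\\
\hline
$d=p$ & uniruled, or induced by an abelian Lie algebra & Thm \ref{T:main}\\
\hline
$d<2p$ & pull-back from a variety of smaller dimension, or with a non-zero transverse symmetry & Thm \ref{T:sym}\\
\hline
\end{tabular}
\medskip
\caption{Foliations of dimension $p$ and degree $d$ on $\PP^n$}\label{table}
\end{table}

\section{Preliminaries}

\subsection{The Algebraic Part of a Foliation}\label{S:algpart}

Every foliation $\F$ on a projective manifold $X$ is the pull-back of a purely transcendental foliation $\G$, possibly of dimension zero, under a dominant rational map $\pi:X\dashrightarrow B$ with irreducible general fiber \cite[\S2]{LPT18}. The foliation by the fibers of $\pi$ is the {\bf algebraic part} of $\F$. A subvariety that is tangent to $\F$ and contains a very general point of $X$ is contracted by $\pi$.

\subsection{Pseudo-effective Divisors}

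We will use the following consequence of the main theorem of Campana and P\u{a}un \cite{CaPa}; see also \cite[\S3]{LPT18}.

\begin{theorem}\label{T:psef}
If a foliation $\F$ on a projective manifold is not uniruled, then $K_\F$ is pseudo-effective.
\end{theorem}

The next lemma is standard.

\begin{lemma}\label{L:exc}
Let $e:\hat X\to X$ be a birational morphism of projective manifolds. A pseudo-effective divisor $D$ on $\hat X$ supported on the exceptional locus of $e$ is effective.
\end{lemma}

\begin{proof}
Let $T$ be a closed positive current in the class of $D$. The positive current $e_*T$ has class zero, so it vanishes. Hence $T$ is supported on the exceptional locus, and is therefore a non-negative combination of the exceptional prime divisors. The classes of these divisors are linearly independent, so this combination is $D$.
\end{proof}

\subsection{Rational Curves and the Tangential Foliation}\label{S:curves}

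A morphism $f:\PP^1\to X$ is {\bf free} if $f^*TX$ is globally generated, and {\bf very free} if $f^*TX$ is ample. The space of free morphisms is smooth, with tangent space $\mathrm H^0(f^*TX)$ at $f$, and the evaluations $\ev_s(f)=f(s)$ are submersions. At a very free $f$ the map $(\ev_0,\ev_\infty)$ to $X\times X$ is a submersion. A general deformation of a free morphism avoids any given subset of codimension two \cite[II.3]{Kollar}.

If $X$ is rationally connected, then it is simply connected, $\mathrm H^i(X,\Oo_X)=0$ for $i>0$, and every finite subset of $X$ lies on a very free curve \cite[Chapter 4]{Debarre}. In particular, a numerically trivial line bundle on $X$ is trivial.

Let $M$ be an open set of free morphisms $f:\PP^1\to X^\circ$ on which the splitting type of $f^*T\F$ is constant. The subspaces
\[
\mathrm H^0(f^*T\F)\subset \mathrm H^0(f^*TX)=T_fM
\]
form a subbundle of $TM$. It is involutive, because it is the intersection of the foliations $\ev_s^*\F$, $s\in\PP^1$. This is the {\bf tangential foliation} $\F_M$ of \cite{LPT18,LPT20}. When $f$ moves in a small plaque of $\F_M$, every point $f(s)$ moves in a plaque of $\F$. In other words, the locally defined maps $u\circ f$ do not change.

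\subsection{Jets of First Integrals}\label{S:jets}

For $x\in X^\circ$ let $P^k_x$ be the algebra of $k$-jets at $x$ of local first integrals of $\F$, that is, of functions $h(u)$. A $k$-jet $j^k_xh$ belongs to $P^k_x$ if and only if $j^{k-1}_x(vh)=0$ for every $v$ in a local frame of $T\F$. The frame can be taken algebraic. Hence $P^k$ is an \emph{algebraic} subbundle of the bundle of $k$-jets of functions on $X^\circ$, even when the first integrals are transcendental.

\subsection{Nash Maps}

A holomorphic map between euclidean open subsets of smooth algebraic varieties is {\bf Nash} if its graph is locally contained in an algebraic variety of the same dimension as the graph. Equivalently, its components in algebraic charts are algebraic functions.

We use the following elementary properties. Nash maps are stable under composition and satisfy the implicit function theorem. They induce Nash maps between spaces of jets of curves. Every finite jet of a map is the jet of a Nash germ. Finally, the preimage $Z$ of an algebraic set under a Nash map is locally contained in an algebraic set of the same dimension as $Z$.

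\section{Algebraicity Lemmata}\label{S:lemmata}

In this section $\F$ is a foliation on an arbitrary projective manifold $X$. For germs of curves $c,c':(\C,0)\to X^\circ$ we write $c\sim_k c'$ if
\[
c(0)=c'(0)\qquad\text{and}\qquad j^k_0(u\circ c)=j^k_0(u\circ c').
\]
This means that $c$ and $c'$ induce the same homomorphism $P^k_{c(0)}\to\C[s]/(s^{k+1})$. By \S\ref{S:jets}, $\sim_k$ is a Zariski-closed equivalence relation on the variety of $k$-jets of curves in $X^\circ$. For a vector bundle $E$ on $\PP^1$ we identify $\mathrm H^0(E(-1))$ with the space of sections of $E$ vanishing at $0$.

\begin{lemma}\label{L:jets}
Let $f:\PP^1\to X^\circ$ be free and let $k\ge\deg f^*N\F$. The Zariski tangent space at $f$ of the algebraic set $\{f' \mid f'\sim_k f\}$ is contained in $\mathrm H^0(f^*T\F(-1))$.
\end{lemma}

\begin{proof}
Let $\sigma\in \mathrm H^0(f^*TX)$ be a tangent vector. Differentiating the equations of $\sim_k$ shows that $\sigma(0)=0$ and that the image $\bar\sigma$ of $\sigma$ in $f^*N\F$ vanishes to order $k+1$ at $0$. The bundle $f^*N\F$ is globally generated, so each of its summands has degree at most $k$. Thus $\bar\sigma=0$.
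\end{proof}

We call $f:\PP^1\to X^\circ$ {\bf good} if it is very free and $f^*T\F$ is trivial. This is a Zariski-open condition.

\begin{lemma}\label{L:good}
Suppose that $\F$ is purely transcendental and $K_\F\equiv0$. Then a general deformation of any very free morphism is good.
\end{lemma}

\begin{proof}
The general deformations form a set $M$ as in \S\ref{S:curves}. The bundle $f^*T\F$ has degree zero, so it is enough to exclude a summand of positive degree. Suppose there is one.

The spaces $\mathrm H^0(f^*T\F(-1))$ define a foliation on $M$, namely the intersection of $\F_M$ with the fibers of $\ev_0$. Its plaque through $f$ is contained in $\{f' \mid f'\sim_kf\}$. For large $k$ the two sets coincide near $f$, by Lemma \ref{L:jets}. So the plaque is an open piece of a smooth algebraic variety.

The positive summand has a section $\sigma$ with $\sigma(0)=0$ and $\sigma(\infty)\ne0$. Choose a germ of algebraic curve in the plaque with tangent vector $\sigma$. Its image under $\ev_\infty$ is a germ of algebraic curve through $f(\infty)$ that is tangent to $\F$. The points $f(\infty)$ fill an open set, which contradicts the hypothesis on $\F$.
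\end{proof}

From now on in this section, $M$ is the space of good morphisms. Each $\ev_s$ maps small plaques of $\F_M$ biholomorphically onto plaques of $\F$. Let $f\in M$, and let $y$ be a point of the plaque of $f(0)$ close to $f(0)$. There is then a unique morphism $f_y$ near $f$, in the plaque of $f$, such that $f_y(0)=y$. It depends holomorphically on $(f,y)$. The differential of $y\mapsto f_y(\infty)$ at $y=f(0)$ is the isomorphism
\[
\tau_f:T_{f(0)}\F\longrightarrow T_{f(\infty)}\F
\]
given by the global sections of the trivial bundle $f^*T\F$.

The next lemma is the heart of the proof of Theorem \ref{T:main}. A map defined on a small subset of $X^\circ$ will be called {\bf leafwise} if it sends every point into its own plaque.

\begin{lemma}\label{L:key}
Suppose that $\F$ is purely transcendental. Let $f_0\in M$ and $x=f_0(0)$. Let $S$ be either the point $x$ or a small neighborhood of $x$, and let $\varphi:S\to X$ be a leafwise Nash embedding close to the inclusion. Then there is a leafwise Nash map $\psi$, defined near $f_0(\infty)$, such that
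\begin{equation}\label{E:key}
f_{\varphi(f(0))}(\infty)=\psi(f(\infty))
\end{equation}
for all $f\in M$ near $f_0$ with $f(0)\in S$. If $\varphi$ depends holomorphically on a parameter, then so does $\psi$, on a fixed neighborhood of $f_0(\infty)$.
\end{lemma}

When $S=\{x\}$, the map $\varphi$ is just an arbitrary point near $x$ in the plaque of $x$.

\begin{proof}
Let $M_S$ be a small neighborhood of $f_0$ in $\ev_0^{-1}(S)$. It is a euclidean open subset of a smooth algebraic variety. The map $\ev_\infty:M_S\to X$ is a submersion, and we may assume that it has connected fibers and a Nash section $\rho$ through $f_0$. These choices do not depend on $\varphi$. Define
\[
H:M_S\longrightarrow \ev_0^{-1}(\varphi(S)),\qquad H(f)=f_{\varphi(f(0))}.
\]
This is a biholomorphism onto an open set, with inverse obtained in the same way from $\varphi^{-1}$.

We first show that $H$ is Nash. Fix $k\ge\deg f_0^*N\F$. If $S$ is open, put $\tilde\varphi=\varphi$, so that $u\circ\tilde\varphi=u$. If $S=\{x\}$, choose a Nash germ $\tilde\varphi:(X,x)\to(X,\varphi(x))$ such that $u\circ\tilde\varphi$ and $u$ have the same $k$-jet at $x$. Since $u\circ H(f)=u\circ f$ near $0\in\PP^1$, in both cases the graph of $H$ is contained in
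\[
Z=\{(f,f')\in M_S\times M \mid \tilde\varphi\circ f\sim_k f'\},
\]
where $f'$ ranges over the component of $M$ containing $f_0$. The set $Z$ is the preimage of an algebraic set under a Nash map. Its fibers over $M_S$ are classes of $\sim_k$. They are discrete by Lemma \ref{L:jets}, because $\mathrm H^0(f'^*T\F(-1))=0$ for good $f'$. Hence $\dim Z=\dim M_S$, and $H$ is Nash.

It follows that $\Phi=\ev_\infty\circ H:M_S\to X$ is a Nash submersion. The point $\Phi(f)$ lies in the plaque of $f(\infty)$. So $\Phi$ maps each fiber of $\ev_\infty:M_S\to X$ into a single plaque of $\F$.

Suppose that $d\Phi(\sigma)\neq0$ for a vector $\sigma$ tangent at $f$ to such a fiber. Take a germ of algebraic curve in the fiber with tangent vector $\sigma$. Its image under $\Phi$ is a germ of algebraic curve through $\Phi(f)$ that is tangent to $\F$. This cannot happen if $\Phi(f)$ is a very general point of $X$. Since $\Phi$ is open, such $f$ are dense in $M_S$. By continuity $d\Phi$ vanishes along all fibers of $\ev_\infty$. Therefore $\Phi=\psi\circ\ev_\infty$ with $\psi=\Phi\circ\rho$, and this $\psi$ has all the stated properties.
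\end{proof}

\section{Foliations with Trivial Canonical Class}

In this section we prove Theorem \ref{T:main}. We begin by showing that the algebraic part is zero. The ingredients of this step are known. The comparison of canonical classes is of the kind used in \cite{LPT18,Druel}, and the final integration is a form of the argument of Esteves and Kleiman \cite{EK}, see also \cite{AD}.

\begin{prop}\label{P:transc}
Let $X$ be rationally connected and let $\F$ be a non-uniruled foliation on $X$ with $-K_\F$ pseudo-effective. Then $K_\F$ is trivial and $\F$ is purely transcendental.
\end{prop}

\begin{proof}
Let $\pi:X\dashrightarrow B$ and $\G$ be as in \S\ref{S:algpart}, and let $\Hh$ be the algebraic part, of dimension $h$. By flattening and resolution we can choose $B$ smooth and projective, and such that no prime divisor of $X$ is mapped into a subset of codimension two of $B$. Then, outside a subset of codimension two of $X$, the map $\pi$ is a morphism to the regular locus of $\G$. There $d\pi$ induces a map $T\F/T\Hh\to\pi^*T\G$, which is generically an isomorphism. Taking determinants we get
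\[
-K_\F+K_\Hh+\pi^*K_\G+R=0
\]
with $R$ effective. Neither $\Hh$ nor $\G$ is uniruled, so all four terms are pseudo-effective by Theorem \ref{T:psef}. The pseudo-effective cone contains no line. Hence all four are numerically trivial, and so $K_\F$ and $K_\Hh$ are trivial.

Suppose that $h>0$. A trivialization of $\det T\Hh$ is an $h$-vector field $v\in \mathrm H^0(X,\bigwedge^hTX)$ without zeros in codimension one. Let $e:\hat X\to X$ be a birational morphism from a projective manifold on which $\pi$ becomes a morphism, and let $\hat\Hh$ be the foliation induced by $\Hh$. The dual $\nu$ of $v$ is a rational section of $K_{\hat\Hh}$ whose divisor is $e$-exceptional. This divisor is pseudo-effective by Theorem \ref{T:psef}, hence effective by Lemma \ref{L:exc}. So $\nu$ restricts to a holomorphic $h$-form on a general fiber $F$ of $\hat X\to B$.

Let $\kappa$ be a K\"ahler form on $X$. The contraction $i_v\kappa^h$ is a $\bar\partial$-closed $(0,h)$-form. Since $\mathrm H^h(X,\Oo_X)=0$, it equals $\bar\partial\gamma$ for a smooth $(0,h-1)$-form $\gamma$. On a dense open subset of $F$ the field $v$ generates $\bigwedge^hTF$, so $e^*\kappa^h=\pm\,\nu\wedge e^*(i_v\kappa^h)$ on $F$. By Stokes' Theorem,
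\[
0<\int_Fe^*\kappa^h=\pm\int_F d(\nu\wedge e^*\gamma)=0 .
\]
This contradiction shows that $h=0$.
\end{proof}

We now attach to $\F$ a sheaf of vector fields on $X^\circ$, in the euclidean topology. Let $\mathcal A_x$ be the set of germs at $x$ of the form
\[
\xi=\frac{\partial\varphi_t}{\partial t}\Big|_{t=0},
\]
where $(t,z)\mapsto\varphi_t(z)$ is holomorphic near $(0,x)\in\C\times X$, $\varphi_0$ is the identity, and each $\varphi_t$ is a leafwise Nash map. The dependence on $t$ is not required to be algebraic. The compositions $\varphi_{at}\circ\varphi'_{bt}$ show that $\mathcal A_x$ is a $\C$-vector space. So $\mathcal A$ is a subsheaf of $\C$-vector spaces of $T\F$. Its definition involves no choice of rational curves.

\begin{prop}\label{P:local}
Suppose that $\F$ is purely transcendental and that $z$ lies on a good curve. Then the evaluation $\mathcal A_z\to T_z\F$ is an isomorphism.
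\end{prop}

\begin{proof}
For surjectivity, choose a good $f_0$ with $f_0(\infty)=z$, and put $x=f_0(0)$. Apply Lemma \ref{L:key} with $S=\{x\}$ and $\varphi(x)=y$, where $y$ varies in the plaque of $x$. We get leafwise Nash maps $\psi_y$ near $z$ that depend holomorphically on $y$. By (\ref{E:key}), $\psi_x$ is the identity and $\psi_y(z)=(f_0)_y(\infty)$. The derivative of $\psi_y$ at $y=x$ in the direction $w\in T_x\F$ is thus an element of $\mathcal A_z$ with value $\tau_{f_0}(w)$. Since $\tau_{f_0}$ is onto, so is the evaluation.

For injectivity, let $\xi\in\mathcal A_z$ be the derivative of a family $\varphi_t$. This time choose a good $f_0$ with $f_0(0)=z$, and apply Lemma \ref{L:key} to $\varphi_t$ on a neighborhood $S$ of $z$. Differentiating (\ref{E:key}) at $t=0$, we find that for $f$ near $f_0$ the vector
\[
\tau_f\big(\xi(f(0))\big)
\]
depends only on $f(\infty)$. Suppose that $\xi(z)=0$. Then $\xi(f(0))=0$ for every $f$ near $f_0$ with $f(\infty)=f_0(\infty)$. As $f_0$ is very free, these points $f(0)$ fill a neighborhood of $z$. Hence $\xi=0$.
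\end{proof}

\begin{proof}[\bf{Proof of Theorem \ref{T:main}}]
Suppose that $\F$ is not uniruled. By Proposition \ref{P:transc} it is purely transcendental and $K_\F$ is trivial.

Let $X'\subset X^\circ$ be the union of the images of all good morphisms. It is Zariski-open, since it is the image of the space of good morphisms under the smooth map $\ev_0$. Let $D\subset X$ be a prime divisor, and take a very free curve through a point of $D$ and a point outside $D$. It has positive intersection number with $D$, so all its deformations meet $D$. By Lemma \ref{L:good} some of them are good. Thus $X'$ meets every prime divisor. Its complement therefore has codimension at least two, and $X'$ is simply connected.

Let $z\in X'$. By Proposition \ref{P:local}, a basis of $\mathcal A_z$ is a frame of $T\F$ near $z$. By the same proposition it is also a basis of $\mathcal A_{z'}$ for all nearby $z'$. So $\mathcal A$ is a local system on $X'$ with $\mathcal A\otimes_\C\Oo=T\F$, and this local system is constant. Its global sections extend to vector fields on $X$ by Hartogs' Theorem. They trivialize $T\F$ on $X'$, and hence on $X$ because $T\F$ is reflexive. We have shown that $T\F=\mathfrak a\otimes\Oo_X$ with $\mathfrak a=\mathrm H^0(X,T\F)$.

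Since $\mathrm H^1(X,\Oo_X)=0$, the group $\mathrm{Aut}^0(X)$ is linear algebraic. By a theorem of Chevalley \cite[Corollary 7.9]{Borel}, $[\mathfrak a,\mathfrak a]$ is the Lie algebra of a connected algebraic subgroup. The orbits of this subgroup are algebraic and tangent to $\F$. As $\F$ is purely transcendental they are points, and so $[\mathfrak a,\mathfrak a]=0$.
\end{proof}

\section{Two Applications}\label{S:applications}

\subsection{Stability of the Tangent Sheaf}

Let $\mathscr A$ be the projective variety of abelian subalgebras of dimension $p=n-q$ in $\mathfrak{sl}(n+1,\C)=\mathrm H^0(\PP^n,T\PP^n)$. As in \cite[\S6]{CP}, the exterior product of a basis of $\mathfrak a\in\mathscr A$ defines, up to a scalar, a possibly zero form $\omega(\mathfrak a)\in \mathrm H^0(\PP^n,\Omega^q(n+1))$. Let $\mathscr A^\circ\subset\mathscr A$ be the open set where the zeros of $\omega(\mathfrak a)$ have codimension at least two. For $\mathfrak a\in\mathscr A^\circ$ the tangent sheaf of $[\omega(\mathfrak a)]$ is $\mathfrak a\otimes\Oo$. So we have an injective morphism $\mathscr A^\circ\to\mathscr F_q(n,p)$.

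\begin{proof}[\bf{Proof of Theorem \ref{T:stable}}]
Write $\mathscr F=\mathscr F_q(n,p)$. For $m\ge1$, let $Z_m\subset\mathscr F\times\PP^n$ be the set of pairs $([\omega],x)$ such that $x$ lies on a rational curve of degree at most $m$ whose tangent vectors annihilate $\omega$. A limit of such curves is a union of rational curves, and the equation holds on each of them. So $Z_m$ is Zariski-closed, and so is
\[
U_m=\{[\omega]\in\mathscr F \mid \{[\omega]\}\times\PP^n\subset Z_m\}.
\]
The uniruled foliations are exactly the points of $\bigcup_mU_m$.

Let $C$ be an irreducible component of $\mathscr F$ through $\F$. No $U_m$ contains $C$, so the non-uniruled foliations are dense in $C$. Consider
\[
I=\{([\omega],\mathfrak a)\in\mathscr F\times\mathscr A \mid i_v\omega=0\text{ for all }v\in\mathfrak a\}.
\]
The projection $I\to\mathscr F$ is proper. By Theorem \ref{T:main} its image contains every non-uniruled foliation, hence it contains $C$. This holds for each $C$, so the image is a Zariski neighborhood of $\F$.

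The fiber of $I$ over $\F$ is the single algebra $\mathfrak a=\mathrm H^0(T\F)$, and $\omega(\mathfrak a)\neq0$. Thus the closed subset $\{\omega(\mathfrak a)=0\}$ of $I$ has a closed image that misses $\F$. It follows that for every $[\omega]$ in a Zariski neighborhood of $\F$ there is an algebra $\mathfrak a\in\mathscr A$ that annihilates $\omega$ and has $\omega(\mathfrak a)\ne0$. The forms $\omega(\mathfrak a)$ and $\omega$ have the same kernel and the same degree, and $\omega$ has no zeros in codimension one. So they are proportional and $\mathfrak a\in\mathscr A^\circ$. This proves the first assertion.

It also shows that $C$ is dominated by an irreducible component of $\mathscr A^\circ$. The dominating map is injective, hence birational.
\end{proof}

For $p=2$ the variety $\mathscr A$ is irreducible, because the variety of commuting pairs of matrices is irreducible \cite{MT}. In that case only one component contains non-uniruled foliations: the component of diagonal algebras found in \cite[\S6]{CP}.

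\begin{example}\rm
Let $n\ge p+2$ and let $\lambda_1,\dots,\lambda_{p+1}\in\C$ be linearly independent over $\mathbb Q$. In affine coordinates consider the foliation $\F$ defined by
\[
\Big(\sum_{i=1}^{p+1}\lambda_i\frac{dx_i}{x_i}\Big)\wedge dx_{p+2}\wedge\dots\wedge dx_n .
\]
It is generated by the vector fields $\sum_{i\le p+1} a_ix_i\,\partial/\partial x_i$ with $\sum\lambda_ia_i=0$, so $-K_\F$ is effective. Take an algebraic curve tangent to $\F$ through a general point. Taking residues shows that $x_1,\dots,x_{p+1}$ have neither zeros nor poles on its normalization. So all the coordinates are constant on the curve, which is absurd. Hence $\F$ is not uniruled, it has degree $p$ by Theorem \ref{T:main}, and Theorem \ref{T:stable} applies. The singular set contains $\{x_1=x_2=0\}$, so \cite[Theorem 2]{CP} does not apply.
\end{example}

\subsection{Poisson Structures}

The symplectic foliation of a holomorphic Poisson structure $\Pi\in \mathrm H^0(X,\bigwedge^2TX)$ is the saturation of the image of $\Pi:\Omega^1_X\to TX$.

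\begin{cor}
Let $\Pi$ be a Poisson structure of any rank on a rationally connected projective manifold $X$. Then either its symplectic foliation is uniruled, or $\Pi\in\bigwedge^2\mathfrak a$ for an abelian Lie algebra $\mathfrak a\subset \mathrm H^0(X,TX)$.
\end{cor}

\begin{proof}
Let $\F$ be the symplectic foliation and $2k$ its dimension. On $X^\circ$ the bivector $\Pi$ is a section of $\bigwedge^2T\F$, and $\Pi^k$ is a non-zero section of $\det T\F$. So $-K_\F$ is effective. If $\F$ is not uniruled, then $T\F=\mathfrak a\otimes\Oo_X$ by Theorem \ref{T:main}. The coefficients of $\Pi$ in a basis of $\bigwedge^2\mathfrak a$ are holomorphic on $X^\circ$, hence constant.
\end{proof}

\section{Foliations with Transverse Symmetries}

In this section $X=\PP^n$ and $\F$ is a foliation of dimension $p$ and degree $d$, defined by $\omega$. We denote by $\mathfrak g$ its Lie algebra of transverse symmetries and by $\mathfrak z$ the center of $\mathfrak g$. Contraction with $\omega$ and the Euler sequence give embeddings of vector bundles on $X^\circ$,
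\begin{equation}\label{E:embed}
N\F\subset\Omega^{q-1}(d+q+1)\subset\Oo(d+2)^{\oplus l}
\end{equation}
for some $l$. In particular $\mathfrak g$ is finite-dimensional and its elements are algebraic sections of $N\F$.

Let $M$ be the space of parametrized lines $f:\PP^1\to X^\circ$ on which $T\F$ has its generic splitting type. We will show that $\mathfrak z$ accounts for the difference between a plaque of $\F_M$ and its Zariski closure. The idea is modelled on Molino's description of the closures of the leaves of a Riemannian foliation \cite{Molino}.

\subsection{Jets along a Line}

For a vector bundle $E$ let $J^kE$ be the bundle of $k$-jets of its sections. For $f\in M$ the Spencer operator
\[
D:f^*J^kE\longrightarrow\Omega^1_{\PP^1}\otimes f^*J^{k-1}E,\qquad D(a\cdot f^*j^kh)=da\otimes f^*j^{k-1}h,
\]
is an algebraic differential operator that depends algebraically on $f$. The following lemma is an elementary case of the theorem of Hironaka and Matsumura \cite{HM}.

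\begin{lemma}\label{L:formal}
Let $\xi^k\in \mathrm H^0(\PP^1,f^*J^k\Oo(m))$, $k\ge1$, be sections that are compatible under truncation and satisfy $D\xi^k=0$. Then they are the jets along $f$ of a homogeneous polynomial of degree $m$.
\end{lemma}

\begin{proof}
Choose homogeneous coordinates $(x_0:x_1:y)$, $y=(y_2,\dots,y_n)$, in which the line is $\{y=0\}$. In the chart $x_0=1$, $x_1=s$, the $\xi^k$ form a series $\sum a_{j\alpha}(s)t^jy^\alpha$, where $t$ is the increment of $s$. The equation $D\xi^k=0$ says that $a_{j\alpha}=a_{0\alpha}^{(j)}/j!$. So the $\xi^k$ are the jets of a section $\sum a_{0\alpha}y^\alpha$ of $\Oo(m)$ on the formal neighborhood of the line. Here $a_{0\alpha}$ is a global section of $\Oo_{\PP^1}(m-|\alpha|)$. Hence the sum is finite and is a polynomial of degree $m$.
\end{proof}

The operator $D$ restricts to $f^*P^k\to\Omega^1_{\PP^1}\otimes f^*P^{k-1}$. Each $\eta\in\mathfrak g$ differentiates first integrals, and so defines a linear map $\eta:f^*P^k\to f^*P^{k-1}$. Let us write these maps locally. Put $c(s)=u(f(s))$, and identify
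\[
f^*P^k=\Oo_{\PP^1}[w_1,\dots,w_q]/(w)^{k+1}
\]
in such a way that the jet of a first integral $h(u)$ is $h(c(s)+w)$. Then
\begin{equation}\label{E:local}
D=\frac{\partial}{\partial s}-\sum_ic_i'(s)\frac{\partial}{\partial w_i},
\qquad
\eta=\sum_i\eta_i(c(s)+w)\frac{\partial}{\partial w_i}.
\end{equation}

A {\bf $k$-equivalence} from $f$ to $f'$ is an isomorphism of bundles of algebras $f^*P^k\to f'^*P^k$ that commutes with $D$ and with every $\eta\in\mathfrak g$. The definition makes sense because such an isomorphism preserves the powers of the nilradical, and so induces an isomorphism $f^*P^{k-1}\to f'^*P^{k-1}$.

\subsection{The Zariski Closure of a Plaque}

\begin{prop}\label{P:closure}
Let $L$ be a small plaque of $\F_M$ and let $\overline L$ be its Zariski closure in $M$. Let $f$ be a very general point of $\overline L$ and let $\sigma\in T_f\overline L\subset \mathrm H^0(f^*T\PP^n)$. Then the image $\bar\sigma$ of $\sigma$ in $\mathrm H^0(f^*N\F)$ is the restriction of an element of $\mathfrak z$.
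\end{prop}

\begin{proof}
The variety $\overline L$ is irreducible, because $L$ is a connected complex manifold. Fix $f_0\in L$ and $k\ge1$. Consider the pairs formed by a point $f\in\overline L$ and a $k$-equivalence from $f$ to $f_0$. They form a scheme $E_k$ of finite type over $\overline L$. Indeed, the homomorphisms $f^*P^k\to f_0^*P^k$ are parametrized by such a scheme, and being a $k$-equivalence is a locally closed condition.

For $f\in L$ we have $u\circ f=u\circ f_0$. By (\ref{E:local}), the map that sends $f^*j^kh$ to $f_0^*j^kh$ for every local first integral $h$ is a $k$-equivalence. It is algebraic by GAGA. So the image of $E_k$ contains $L$, and $E_k\to\overline L$ is dominant. We apply generic smoothness to the reduced scheme of $E_k$. It gives a dense open subset $V_k$ of the smooth locus of $\overline L$ such that every tangent vector at a point of $V_k$ lifts to $E_k$. We take $f\in\bigcap_kV_k$.

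Regard $\sigma$ as a deformation $f_\epsilon$ of $f$ over $\C[\epsilon]/(\epsilon^2)$. A lift of $\sigma$ is a $k$-equivalence from $f_\epsilon$ to $f_0$. Compose it with the inverse of its reduction modulo $\epsilon$. We obtain a $k$-equivalence
\[
\gamma:f_\epsilon^*P^k\longrightarrow f^*P^k\otimes\C[\epsilon]/(\epsilon^2)
\]
that is the identity modulo $\epsilon$.

Locally $u\circ f_\epsilon=c+\epsilon\bar\sigma$, and $\gamma(w_i)=w_i+\epsilon\,\theta_i(s,w)$. The relation $\gamma(w_i)^{k+1}=0$ forces $\theta_i(s,0)=0$. Put
\[
\xi_i=\bar\sigma_i(s)+\theta_i(s,w),\qquad \xi^k=\sum_i\xi_i\frac{\partial}{\partial w_i}.
\]
For every local first integral $h$ we have, modulo $(w)^{k+1}$,
\[
\gamma\big(h(c+\epsilon\bar\sigma+w)\big)=h(c+w)+\epsilon\sum_i\xi_i\,\frac{\partial h}{\partial u_i}(c+w).
\]
The left-hand side is $\gamma(f_\epsilon^*j^kh)$, which does not depend on the choice of $u$. Therefore the $\xi_i$ transform like the components of the jet of a vector field on the local space of leaves. So $\xi^k$ is a global section of $f^*J^kN\F$. It has the following properties.
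\begin{enumerate}
\item[(i)] At every point it is the $k$-jet of a local transverse symmetry, and its $0$-jet is $\bar\sigma$.
\item[(ii)] $D\xi^k=0$.
\item[(iii)] $[\xi^k,\eta]=0$ modulo $(w)^k$ for every $\eta\in\mathfrak g$.
\end{enumerate}
Property (i) holds by construction. For (ii), apply the identity $\gamma D=D\gamma$ to $w_i$. By (\ref{E:local}) it reads $-c_i'-\epsilon\bar\sigma_i'=-c_i'+\epsilon D\theta_i$, that is, $D\xi_i=0$. For (iii), apply $\gamma\eta=\eta\gamma$ to $w_i$. The coefficient of $\epsilon$ gives $\xi^k(\eta_i)=\eta(\theta_i)=\eta(\xi_i)$.

For each $k$, the sections that satisfy (i), (ii) and (iii) thus form a non-empty affine space of finite dimension. The truncation maps between these spaces are affine, so their inverse limit is non-empty. Take an element of the limit. By (\ref{E:embed}) and Lemma \ref{L:formal}, it is the jet along $f$ of a global section $\xi$ of $\Oo(d+2)^{\oplus l}$.

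The formal germ of $\xi$ at $f(0)$ lies in $N\F$, is constant along the plaques in the frame $\partial/\partial u_i$, and commutes with $\mathfrak g$. By the identity principle the same holds on all of $X^\circ$. Hence $\xi\in\mathfrak z$, and $f^*\xi=\bar\sigma$.
\end{proof}

\begin{proof}[\bf{Proof of Theorem \ref{T:sym}}]
Choose a maximal set of elements $\xi_1,\dots,\xi_m\in\mathfrak z$ that are linearly independent at a general point. Let $T\F^+\subset T\PP^n$ be the saturated subsheaf containing $T\F$ such that $T\F^+/T\F$ is generically spanned by them. Let $\alpha_1,\dots,\alpha_m$ be the rational sections of $(T\F^+)^*$ that vanish on $T\F$ and are dual to the $\xi_i$.

The $\xi_i$ commute. So near a general point we can choose $u$ such that $\xi_i=\partial/\partial u_i$. This shows that $\F^+$ is a foliation, with first integrals $u_{m+1},\dots,u_q$, and that $\alpha_i=du_i$ on its leaves.

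Let $\pi:\PP^n\dashrightarrow B$ define the algebraic part of $\F^+$. A general fiber $F$ is tangent to $\F^+$. Hence the $\alpha_i$ restrict to closed rational $1$-forms on $F$, and their common kernel is $T\F\cap TF$.

It remains to bound the dimension of this kernel. Choose $f_0\in M$ such that $x=f_0(0)$ is a very general point of $\PP^n$, and let $L$ be a small plaque of $\F_M$ through $f_0$. By Proposition \ref{P:closure}, the closure of $\ev_0(\overline L)$ is tangent to $\F^+$. It contains $x$, so by \S\ref{S:algpart} it lies in the fiber $F$ through $x$. In particular $\ev_0(L)\subset F$. Therefore $T_x\F\cap T_xF$ contains the values at $0$ of all global sections of $f_0^*T\F$. Its dimension is thus at least the number $a$ of summands of non-negative degree in $f_0^*T\F$.

On a line, $T\PP^n$ restricts to $\Oo(2)\oplus\Oo(1)^{n-1}$, where $\Oo(2)$ is the tangent bundle of the line. A general line is not tangent to $\F$, so all summands of $f_0^*T\F$ have degree at most one. Their degrees add up to $p-d$, whence
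\[
p-d\le a-(p-a).
\]
So $a\ge p-d/2$, which proves (1). If $\mathfrak z=0$, then $\F^+=\F$ and the algebraic part of $\F$ has dimension at least $p-d/2$. This proves (2).
\end{proof}

For $d=2p$ the alternative in the last row of Table \ref{table} can fail. Jouanolou's foliation of degree two on $\PP^2$ has no invariant algebraic curve \cite{Jouanolou}. So it has no rational first integral, and it is not defined by a closed rational $1$-form, whose poles would be invariant.

Two problems remain open here. Theorem \ref{T:main} does not treat manifolds that are not rationally connected. There Calabi--Yau factors must appear, as in \cite{LPT18}, and it would be interesting to combine our method with the maximal rationally connected fibration. Theorem \ref{T:stable} does not describe the components of $\mathscr F_q(n,n-q)$ that consist of uniruled foliations. These contain linear pull-backs of arbitrary foliations, so a description of them would have to be inductive.

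\end{document}
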